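\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{mythm}{Theorem}
\newtheorem{thmlet}{Theorem}
\renewcommand{\thethmlet}{\Alph{thmlet}}
\newtheorem{prp}{Proposition}[section]
\newtheorem{lmm}[prp]{Lemma}
\def\C{\mathbb C}\def\R{\mathbb R}\def\Q{\mathbb Q}\def\P{\mathbb P}
\def\M{\overline{\mathcal M}}
\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cK{\mathcal K}\def\cS{\mathcal S}
\def\Si{\Sigma}\def\om{\omega}\def\be{\beta}\def\ka{\kappa}
\def\ep{\epsilon}\def\ze{\zeta}\def\la{\lambda}\def\si{\sigma}
\def\dbar{\bar\partial}\def\inj{\operatorname{inj}}
\def\lr#1{\langle#1\rangle}
\def\tr#1{\llbracket#1\rrbracket}

\begin{document}
\title{Volume Bounds for the Gromov-Witten Classes\\ of Symplectic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

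\begin{abstract}
\noindent
We bound the integral of a Gromov-Witten class of a compact symplectic manifold
over any subvariety of the Deligne-Mumford space by the Weil-Petersson volume of
the subvariety, times a factor exponential in the genus, the energy, and the
number of marked points. This yields Zinger's conjectured bound on descendant
invariants with the optimal dependence on the genus. We also prove his vanishing
conjecture, without the monotonicity assumption.
\end{abstract}
\tableofcontents

\section{Introduction}

Zinger~\cite{Z2} expressed the descendant Gromov-Witten (or GW-) invariants
of~$\P^{n-1}$ through genus~0 series and certain structure coefficients.
By estimating these coefficients, he obtained an energy bound in each genus and
a vanishing criterion, and he conjectured that both extend to general symplectic
manifolds. The structure coefficients are integrals of $\psi$-classes against
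the GW-classes
$$\Omega_{g,N,\be}(H_1,\ldots,H_N)\in H^*(\M_{g,N};\Q).$$
Our main result, Theorem~\ref{main_thm} in Section~\ref{main_sec}, bounds these
classes themselves. It applies to every compact symplectic manifold and every
subvariety of~$\M_{g,N}$, with one constant for all genera.
Its first consequence is the following.

\begin{mythm}\label{bound_thm}
Let $(X,\om)$ be a compact symplectic manifold and $H_1,\ldots,H_k\in H^*(X;\Q)$.
There is $C>0$ such that
$$\big|\lr{b_1!\,\tau_{b_1}H_{c_1},\ldots,b_N!\,\tau_{b_N}H_{c_N}}^X_{g,\be}\big|
\le(2g+N)!\;C^{\,g+N+\om(\be)}$$
for all $g,N,b_s\ge0$, $c_s\in\{1,\ldots,k\}$, and $\be\in H_2(X)$.
\end{mythm}

For fixed $g$, this gives \cite[Conjecture~1]{Z2}, apart from the single number
with $\be=0$ and $N=0$, for which the conjectured inequality has no free constant.
The factor $(2g+N)!$ is optimal up to an exponential. Already for a point,
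$$(3g-3+N)!\,\lr{\tau_{3g-3+N}\tau_0^{N-1}}_g=\frac{(3g-3+N)!}{24^g\,g!}\,.$$

\begin{mythm}\label{van_thm}
Let $(X,\om)$ be a compact symplectic manifold. Suppose that, for some
$\om$-compatible~$J$, every non-constant $J$-holomorphic sphere has Chern number
at least~$\nu_X$. Let $2g+N\ge3$ and $H_s\in H^{2c_s}(X;\Q)$. If
$S\subset\{1,\ldots,N\}$ satisfies
$$b_s+c_s<\nu_X\quad\forall\,s\in S\qquad\hbox{and}\qquad
\sum_{s\in S}b_s>3g-3+N,$$
then $\lr{\tau_{b_1}H_1,\ldots,\tau_{b_N}H_N}^X_{g,\be}=0$.
\end{mythm}

This is \cite[Conjecture~2]{Z2}, with the minimal Chern number understood as the
minimum of $c_1$ on holomorphic spheres. Unlike Theorem~\ref{bound_thm},
it is a short consequence of the formula of Kontsevich and Manin~\cite{KM}.

The fixed-genus bound was proved for projective complete intersections in genus~0,
with powers of the hyperplane class as insertions, in~\cite{Z1}, and for
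$\P^{n-1}$ in~\cite{Z2}. Coates and Iritani~\cite{CI} obtained convergence in all
genera on a common domain from genus~0 convergence and semisimplicity.
For torus actions with isolated fixed points and one-dimensional orbits,
Iritani~\cite{Ir} proved a fixed-genus bound without the factors~$b_s!$;
see also \cite{LLYZ,Mil} for genus~0. For general projective varieties,
McLean~\cite{Mc} bounded the primary genus~0 invariants by a factorial of a
multiple of the degree. Quantitative forms of Gromov compactness appear
in~\cite{Gr,Sw}.

We bound a GW-invariant by the expected number of solutions of a randomly perturbed
Cauchy-Riemann equation, computed by the area formula as in the Kac-Rice method.
The perturbations are inhomogeneous terms as in~\cite{RT} and are multivalued as
in~\cite{FO}. They are attached to two kinds of points on the domain.
The points of the first kind follow the energy of the map. They are intersections
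with a codimension~2 submanifold, in the spirit of~\cite{CM}, and Brody's rescaling
argument~\cite{Br} shows that there are enough of them. The points of the second
kind follow the topology of the domain and come from random ample divisors in the
universal curve. Everything is local in the hyperbolic geometry of the punctured
domain, so each unit of hyperbolic area costs a bounded factor on average.
The Khovanskii-Teissier inequalities control the resulting volumes.

We use the virtual class defined by global Kuranishi charts \cite{AMS,HS} and its
standard properties (deformation invariance, splitting, and the divisor equation);
see~\cite{Hi}. The features of the construction that we need are recalled in
Section~\ref{vfc_subs}.

Section~\ref{main_sec} states Theorem~\ref{main_thm} and deduces
Theorems~\ref{bound_thm} and~\ref{van_thm}. The perturbations are constructed in
Section~\ref{pert_sec}, and their solutions are counted in Section~\ref{pf_sec}.
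Three self-contained counting lemmas are postponed to Section~\ref{comb_sec}.

\section{Main theorem and its consequences}\label{main_sec}

For $2g+N\ge3$, the class $\Omega_{g,N,\be}(H_1,\ldots,H_N)$ is Poincar\'e dual to
the push-forward to $\M_{g,N}$ of
$\prod\mathrm{ev}_s^*H_s\cap[\overline{\mathfrak M}_{g,N}(X,\be)]^{\rm vir}$.
Let $\ka=\pi_*\psi_{N+1}^2\in H^2(\M_{g,N};\Q)$. The class $\ka$ is ample and the
classes $\psi_s$ are nef~\cite{Co}. We normalize the Weil-Petersson form
$\om_{\rm WP}$ to represent~$\ka$.

\begin{thmlet}\label{main_thm}
Let $(X,\om)$ be a compact symplectic manifold and $H_1,\ldots,H_k\in H^*(X;\Q)$.
There is $C>0$ such that
$$\bigg|\int_Z\Omega_{g,N,\be}(H_{c_1},\ldots,H_{c_N})\bigg|
\le C^{\,g+N+\om(\be)}\int_Z\frac{\ka^{\dim Z}}{(\dim Z)!}$$
for all $g,N$ with $2g+N\ge3$, all $\be$ and $c_s$, and all irreducible closed
subvarieties $Z\subset\M_{g,N}$.
\end{thmlet}

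The class of $Z$ need not be tautological, and $Z$ may lie in the boundary.
If $Z$ is a point, the theorem bounds the counts with fixed domain by a pure
exponential.

Call a class \textsf{effective} if it is represented by a $J$-holomorphic nodal curve.
Such classes satisfy $\|\be\|\le C\om(\be)$. By deformation invariance, we may thus
assume that $[\om]$ is integral. We fix a compatible~$J$ and write $d=\om(\be)$.
The number of effective classes of area at most~$d$ is polynomial in~$d$.
Hence $\be$ has at most $C^{d+j}$ ordered decompositions into $j$ effective classes.
By multilinearity, we may take the $H_i$ to be any basis of $H^*(X;\Q)$.

\subsection{Proofs of Theorems~\ref{bound_thm} and~\ref{van_thm}}

Define endomorphisms $S_{j,\be}$ of $H^*(X)$ by $S_{0,0}=\mathrm{id}$ and
$$(S_{j,\be}H,H')=\lr{\tau_{j-1}H,H'}_{0,\be}\qquad\hbox{if}~j\ge1,~\be\ne0;$$
all other $S_{j,\be}$ are zero. For $2g+N\ge3$, the formula of~\cite{KM} reads
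\begin{equation}\label{KM_e}
\lr{\tau_{b_1}H_1,\ldots,\tau_{b_N}H_N}_{g,\be}
=\sum_{\substack{\be_0+\ldots+\be_N=\be\\0\le j_s\le b_s}}
\int_{\M_{g,N}}\!\!\Omega_{g,N,\be_0}(S_{j_1,\be_1}H_1,\ldots,S_{j_N,\be_N}H_N)
\prod_s\psi_s^{b_s-j_s}.
\end{equation}
It follows from the splitting property, because the two $\psi$-classes at the
$s$-th point differ by the divisor on which that point lies alone on a rational
subcurve attached at one node.

\begin{proof}[Proof of Theorem~\ref{van_thm}]
The class $S_{j,\be'}H_s$ has degree $2(c_s+j-c_1(\be'))$. This is negative if
$s\in S$, $j\le b_s$, and $\be'\ne0$ is the class of a genus~0 stable map.
So $j_s=0$ for all $s\in S$ in every nonzero term of~\eqref{KM_e}.
The product of the $\psi$-classes then has degree above $\dim\M_{g,N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bound_thm}]
For rational $t>0$, the class $\prod(\psi_s+t\ka)^{b_s}$ is dual to an effective
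rational cycle. Theorem~\ref{main_thm} and $t\to0$ give
\begin{equation}\label{anc_e}
\Big|\int\Omega_{g,N,\be}\prod\psi_s^{b_s}\Big|
\le C^{g+N+d}\int e^{\ka}\prod\psi_s^{b_s}
\le C_1^{g+N+d}\,\frac{(2g+N)!}{\prod b_s!}\,.
\end{equation}
The second inequality combines two known estimates \cite{Gru}, \cite[Section~3]{Mi}:
$$\prod_s4^{b_s}(2b_s+1)!!\int e^{2\pi^2\ka}\prod\psi_s^{b_s}
\le\int e^{2\pi^2\ka}\le C^{g+N}(2g+N)!\,.$$

Let $(A_\be H,H')=\lr{\om,H,H'}_{0,\be}$. Theorem~\ref{main_thm} for $\M_{0,3}$ gives
$|A_\be|\le C^{d+1}$. By the divisor equation and~\eqref{KM_e},
$$d\,S_{j,\be}=[\om,S_{j-1,\be}]+\sum_{\be'\ne0}A_{\be'}S_{j-1,\be-\be'}\,.$$
Iterate this relation $j$ times, as is usual for the quantum differential equation
(cf.~\cite{CI}). The operator $[\om,\cdot]$ is nilpotent, say of order~$n'$.
In a nonzero term, the area therefore drops at least once in every $n'$ steps.
The $i$-th denominator from the end is then at least $i/n'$, and so
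$|S_{j,\be}|\le C^{j+d}/j!$.

Substitute this and~\eqref{anc_e} into~\eqref{KM_e}. The sums over $j_s$ contribute
$2^{b_s}/b_s!$, and $\sum b_s\le C(g+N+d)$ by the dimension constraint.
This proves the claim for $2g+N\ge3$.
In the remaining cases, $\be\ne0$ and we add marked points by the divisor equation.
Each correction term lowers some $b_s$ by~1 and multiplies an insertion by~$\om$.
The process thus ends after boundedly many steps and costs a polynomial in~$d$.
\end{proof}

\subsection{Reduction to generically smooth families}

From now on, $\M$ is a finite product of spaces $\M_{g_j,N_j}$, viewed as a moduli
space of possibly disconnected curves. Let $\Omega$ be a product of classes
$\Omega_{g_j,N_j,\be_j}$ with basis insertions and $\ka$ be the sum of the
$\ka$-classes. Put
$$\chi=\sum(2g_j-2+N_j),\qquad n=\chi+\sum\om(\be_j).$$
Let $B$ be a smooth projective variety of pure dimension with a morphism to the
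stack~$\M$. We assume that each component of $B$ maps generically finitely onto
its image and has smooth generic fiber.

\begin{prp}\label{main_prp}
There is $C$, depending only on $X,\om,J$ and the basis, such that
$|\int_B\Omega|\le C^n\int_Be^{\ka}$.
\end{prp}

To deduce Theorem~\ref{main_thm}, normalize the generic curve over $Z$ and take
for $B$ a suitable alteration of~$Z$. The class $\ka$ restricts to the sum of the
$\ka$-classes of the components. By the splitting property, $\Omega_{g,N,\be}$
restricts to a sum of at most $C^n$ classes~$\Omega$, with coefficients at most~$C^n$.

Below, the constants $C$ and $c$ never depend on $\M$, $\be_j$, or~$B$.
We write $x\asymp y$ if $cy\le x\le Cy$. The disc $\{|\ze|<R\}$ is denoted by~$D_R$.

\section{Random perturbations}\label{pert_sec}

\subsection{Curves and maps}

A \textsf{curve} is a nodal marked curve $\Si$ with stabilization in~$\M$.
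The complement of its nodes and marked points is~$\Si^*$. A \textsf{tail} is a
connected genus~0 subcurve without marked points that meets the rest in one node.
For an irreducible component $\Si_\alpha$, let $\Si_\alpha'$ be
$\Si_\alpha\cap\Si^*$ together with the nodes at which tails not containing
$\Si_\alpha$ are attached. This surface is hyperbolic if $\Si_\alpha$ survives
stabilization, is $\C$ if $\Si_\alpha$ lies in a tail, and is $\C^*$ otherwise.
In the first case, $d(\cdot,\cdot)$ and $\inj$ denote its distance and
injectivity radius.

For $x\in\Si'_\alpha$, let $\exp_x$ be the holomorphic universal covering of
$\Si_\alpha'$ by a disc of radius $R\le\infty$ centered at $0\in T_x\Si_\alpha$,
with $\exp_x(0)=x$ and differential the identity. For $v\in T_x\Si_\alpha$, put
$$|v|_h=|v|/R,\qquad
|v|_0=\max\big(\{4|v|_h\}\cup\{|v/v'|:v'\ne0,~\exp_xv'=x\}\big).$$
The map $\exp_x$ is injective on $\{|v|_0<\frac12\}$. When curves degenerate,
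$|v|_h$, $|v|_0$, and the maps $\ze\mapsto\exp_x(\ze v)$ vary continuously,
the last away from the nodes. This is the continuity of the hyperbolic metric on
the surviving components, and follows from Koebe's distortion theorem on the others.

For a finite set $Q\subset\Si^*$, let $\rho_Q$ be the hyperbolic length element
on the hyperbolic components of $\Si^*-Q$. Suppose $(\Si,Q)$ is stable.
Its \textsf{necks} are the collars of the short geodesics and the cusp neighborhoods
of the nodes. Modify $\rho_Q$ to a smooth metric $\rho$ which is a flat cylinder of
circumference $2\pi$ on each neck and a Euclidean disc of fixed size at each marked
point and point of~$Q$. Let $h$ be the $\rho$-distance to the complement of the necks.
The thick-thin decomposition, the Schwarz lemma, and Koebe's theorem give the
following, with absolute constants.
\begin{itemize}
\item The metric $\rho$ has bounded geometry, and $\rho\le C(1+h)\rho_Q$.
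\item The curve is covered by at most $C(\chi+|Q|)$ necks and discs of fixed size,
with bounded overlap.
\item $\rho\le C|d\ze|$ on $D_{1/2}$ for every embedded disc $D_1$ which avoids the
nodes and contains at most one marked point or point of~$Q$.
\end{itemize}

Let $\cB$ be the space of triples $(b,\Si,u)$, where $b\in B$, the stabilization
of $\Si$ is identified with the fiber over~$b$, and $u:\Si\to X$ is a map in the given
classes, smooth on each component, such that
\begin{equation}\label{pos_e}
\chi_\alpha+3\int_{\Si_\alpha}u^*\om>0\qquad\forall\,\alpha.
\end{equation}
Here $-\chi_\alpha$ is the Euler characteristic of $\Si_\alpha\cap\Si^*$.
Convergence in $\cB$ means uniform convergence in a local family of domains, smooth
away from the nodes. By~\eqref{pos_e}, no tail has small image.
Stable $J$-holomorphic maps satisfy~\eqref{pos_e}.

We use a standard estimate on cylinders; cf.~\cite[Section~4.7]{MS}.
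Let $m(s)$ be the $L^4$-norm of $du$ on $[s-1,s+1]\times S^1$.
There is $L_0$ such that
\begin{equation}\label{cyl_e}
m(0)\le\tfrac12\max_{|s|\le L_0}m(s)+C\sup|\dbar_Ju|
\end{equation}
whenever $u$ maps $[-L_0-1,L_0+1]\times S^1$ to a set of sufficiently small diameter.
Indeed, work in a chart where $J$ is nearly standard and subtract a solution of the
linear $\dbar$-equation. The remainder is holomorphic, and its derivative has no
constant Fourier mode. Fix $\delta>0$ so that $|du|\le\delta$ implies the diameter
condition. Iterating~\eqref{cyl_e} shows that, for $|du|\le\delta$ on
$[-T,T]\times S^1$,
\begin{equation}\label{decay_e}
|\dbar_Ju|\le\ep_1+e^{-(T-|s|)}\quad\Longrightarrow\quad
m(s)\le C\ep_1+Ce^{-c(T-|s|)}.
\end{equation}

\subsection{Sites}

Let $\cK_0$ be the set of $J$-holomorphic maps $u:D_1\to X$ with $|du(0)|=\delta/4$
and $|du|\le\delta/2$. It is compact in $C^\infty_{\rm loc}$.

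\begin{lmm}\label{p_lmm}
There is a smooth map $p:X\to\C$ with regular value~$0$ such that $pu$ has a
nondegenerate zero in $D_{1/4}$ for every $u\in\cK_0$.
\end{lmm}

\begin{proof}
Each $u\in\cK_0$ is an immersion at~0. So $\cK_0$ is a finite union of compact
sets $\cK_j$ with the following property. There is a submersion $p_j$ from an open
subset of $X$ to~$\C$, with strictly $J$-plurisubharmonic real part, such that $p_ju$
is a local diffeomorphism at~0 for all $u\in\cK_j$.
The preimage under $u\in\cK_0$ of a fiber of $p_j$ has empty interior.

Suppose disjoint compact pieces of such fibers have been chosen, one of which is met
transversally in its interior by $u|_{D_{1/4}}$ for each
$u\in\cK_1\cup\ldots\cup\cK_{j-1}$. Each $u\in\cK_j$ meets some fiber of $p_j$
transversally away from these pieces. By compactness, finitely many further disjoint
pieces suffice for~$\cK_j$. Finally, let $p$ equal $p_j$ minus the appropriate
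constant near each piece, and extend it generically.
\end{proof}

Let $Y=p^{-1}(0)$. Embed $X$ in a Euclidean space so that $p$ is an orthogonal
projection. Fix a large $M$ and then a small~$r$. Suppose $u\in\cB$ and $x\in\Si^*$
is a zero of $pu$ at which $\ell=d_x(pu)$ is invertible. Write $u_x(v)$ for
$u(\exp_xv)$ or, if a tail is attached there, for any value of $u$ on that tail.
Let $\si_x$ be the largest of the numbers
\begin{gather*}
1,\qquad \sup_{v\ne0}\frac{\max(|d_xu||v|,|v|_0)}{M|\ell v|},\qquad
\frac{100}{r^2}\sup_{|\ell v|\le3r}(3r-|\ell v|)\big|u_x(v)-u(x)-d_xu(v)\big|,\\
10\sup_{|\ell v|\le r}\big|d_v(pu_x)\circ\ell^{-1}-\mathrm{id}\big|.
\end{gather*}
Each of them is considered only if the preceding ones are less than~5.
We call $x$ a \textsf{site} if $\si_x<5$ and a \textsf{strong site} if $\si_x=1$.
Let $P$ be the set of strong sites and $Q=\{x:\si_x\le4\}$.

\begin{lmm}\label{site_lmm}
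For suitable $M$ and $r$, the following hold.
\begin{enumerate}
\item For a site $x$, the ellipse $\{|\ell v|\le2r\}$ embeds in $\Si^*$ and contains
no other zero of~$pu$. The component $I_x$ of $\{|pu|<r/2\}$ through $x$ is a disc
inside $\{|\ell v|\le r\}$ of energy at least~$c$. The discs $I_x$ are disjoint.
\item If $D_1\subset\Si^*$ is an embedded disc and $u|_{D_{1/2}}$ is sufficiently
$C^2$-close to an element of~$\cK_0$, then $D_1$ contains a strong site.
\item If $u_k\to u$ in $\cB$, every site of $u$ continues uniquely to sites of~$u_k$,
and $\si$ is continuous along them. Sites $x_k$ of $u_k$ with $\sup\si_{x_k}<5$
subconverge to a site of~$u$.
\end{enumerate}
\end{lmm}

\begin{proof}
(1) We take $15Mr<\frac14$. On $\{|\ell v|\le2r\}$, the map $u_x$ is within $r/20$ of
its linearization. So no tail is attached there, and all zeros of $pu_x$ lie in
$\{|\ell v|\le r\}$. On this convex set, $pu_x$ is an embedding by the last condition.
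Thus $pu$ maps $I_x$ diffeomorphically onto~$D_{r/2}$.

(2) Lemma~\ref{p_lmm} and compactness give a zero $x$ with $|\ell^{-1}|\le C$.
By Koebe's theorem, $|v|_0\le C|v|$ and $\exp_xv=x+v+O(|v|^2)$ in the coordinate
of~$D_1$. The second number is thus below~1 for $M$ large, and the last two are then
$O(r)$.

(3) Suppose $x_k$ tends to a node or a marked point. The small circle through $x_k$
around it has image of diameter less than $r/2$, and so lies in~$I_{x_k}$.
It therefore bounds a disc in $\Si_k^*$ with image of diameter $O(Mr)$.
This is impossible at a marked point, and at a node it produces a tail of $\Si$
with small image. So $x_k\to x\in\Si^*$.
If $d_x(pu)$ is not invertible, the second condition forces $d_xu=0$ and
$|\cdot|_0=0$. Then $x$ lies on a tail, and the ellipses exhaust
$\Si'_\alpha\cong\C$. This again gives a tail with small image.
The remaining claims follow from the implicit function theorem and the continuity
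of~$\exp$.
\end{proof}

\subsection{Frames and weights}\label{frame_subs}

The construction depends on a large constant $A$ and small constants $c_0$ and~$\ep$,
which will be chosen in this order. A \textsf{frame} is given by a nonzero vector
$v\in T_x\Si_\alpha'$ with $|v|_0\le3$ and $|v|_h\le1/(8A)$. It determines the immersion
$$\phi:D_{4A}\to\Si'_\alpha,\qquad\phi(\ze)=\exp_x(\ze v),$$
which is injective on discs of radius~$c$. We use two kinds of frames, each with a
weight~$w_\phi$. Write $\tr{s}=\min(1,\max(0,s))$.

\medskip\noindent{\it Site frames.}
Let numbers $t_x\ge1$, $x\in Q$, be given. A point $x\in Q$ lying on $\Si_\alpha$ or
on a tail attached to it determines a point $x_\alpha\in\Si'_\alpha$.
An \textsf{arc} from $x$ to $y\in Q$ is a nonzero vector $v$ with
$\exp_{x_\alpha}v=y_\alpha$ for some~$\alpha$; we allow $y=x$.
If two arcs $v,v'$ from $x$ lie on different components, we set $|v'/v|=0$ if the
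component of $v'$ is the closer one to~$x$, and $|v'/v|=\infty$ otherwise.
For $k\ge0$, let
$$\Gamma_k(v)=\min\Big\{\tr{3-t_x},~\tr{3-|v|_0},~\tr{2-16A|v|_h},~
1-\max\min_{1\le i\le k+1}\big\{\tr{4-t_{q_i}},\tr{2-20|v_i/v_{i-1}|}\big\}\Big\}.$$
The maximum is over all sequences of arcs $v_1,\ldots,v_{k+1}$ from $x$, with
endpoints $q_i$, and $v_0=v$. If $\bar v$ is the reversed arc, the weight of the frame
defined by $v$ is
$$w_\phi=\sum_{k,k'\ge0}K^{-k-k'}\,\Gamma_k(v)\Gamma_{k'}(\bar v),$$
where $K$ is a large absolute constant. Thus a frame is penalized for each smaller
scale at which one of its endpoints sees another site.
Points with $t_x\ge4$ do not affect the weights.

\medskip\noindent{\it Auxiliary frames.}
Let $c_1=c_0/(1000A)$. A \textsf{cell} is a hyperbolic disc of radius $c_1$ in a fiber
over~$B$, centered at a point with $\inj\ge\frac34c_0$.
Suppose we are given finitely many holomorphic sections $y_1,y_2,\ldots$ of the
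family over~$B$ such that every cell contains one of them, and \textsf{amplitudes}
$1\ge a_1\ge a_2\ge\ldots>0$. They will be chosen in Section~\ref{aux_subs};
no constant depends on them.
Let $\delta_{i,k}$ be the $k$-th smallest of the distances $d(y_i,y_l)$ with $l<i$,
or $\infty$ if there is none. Put
$$w_i=a_i\tr{4\inj(y_i)/c_0-1}\sum_{k\ge1}k^{-3}\tr{\delta_{i,k}/c_1-1}.$$
The short vector from $y_i$ to $y_l$ defines a frame of weight
$$w_\phi=w_iw_l\,\tr{d(y_i,y_l)/c_1-1}\,\tr{21-d(y_i,y_l)/c_1}.$$

\medskip\noindent{\it The perturbation.}
Choose compactly supported smooth sections $\la_1,\la_2,\ldots$ of $TX$ over
$D_A\times X$ with dense span and with $\sum_i|\la_i|_{C^j}<\infty$ for all~$j$.
Given parameters $\tau_x\in[0,1]$ and $e_{\phi,i}\in[-1,1]$, set
\begin{equation}\label{nu_e}
t_x=\si_x+\tau_x,\qquad
\nu=\ep\sum_\phi\sum_iw_\phi\,e_{\phi,i}\,\phi_*(\la_i\,d\bar\ze).
\end{equation}
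A \textsf{solution} is an element of $\cB$ with $\dbar_Ju=\nu(\cdot,u)$.
By Lemma~\ref{site_lmm}(3) and the continuity of~$\exp$, only finitely many sites and
frames matter near a given point of~$\cB$, and they and their weights vary
continuously. The parameters will be independent and uniformly distributed.

In what follows, $f$ denotes a local inverse of a frame~$\phi$.

\begin{lmm}\label{f_lmm}
Let $\phi$ be a site frame or a frame with $|v|_h\ge c$, and let $|f(z)|\le3A$.
Then $|df|\le C\rho_Q$ at~$z$. If $z$ lies on the middle circle of an embedded
cylinder $[-T,T]\times S^1\subset\Si^*-Q$ with $T\ge1$, then $|df(z)|\le Ce^{-T}$.
If $z$ is the center of an embedded unit disc which avoids the nodes and contains at
most one marked point or point of~$Q$, then $|df(z)|\le C$.
\end{lmm}

\begin{proof}
On the preimage of $\Si^*-Q$, the coordinate $\ze$ omits $0$ and~$1$ or is bounded.
The Schwarz lemma gives the first claim, even for $|f|<4A$.
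For $T$ large, $f$ thus continues along the middle circle to a path of length $O(1/T)$.
This path closes up, as $\phi$ is injective on small discs. So the whole cylinder lifts
to the $\ze$-plane. The Jordan domain obtained by filling it in omits one of $0,1$
or is bounded. By Koebe's theorem, $|df(z)|\le Ce^{-T}$.
The last claim follows from the first if $z$ is far from the special point, and from
the second, applied to a cylinder around that point, otherwise.
\end{proof}

The proof also shows that frames stay at a definite $\rho$-distance from the marked
points. If $(\Si,Q)$ is stable, the lemma gives $|df|\le Ce^{-h}\rho$.

Call a family of numbers $c_\phi\ge0$ \textsf{sparse} if, for all $z$ and $s>0$,
the sum of $c_\phi$ over all local inverses with $|f(z)|\le A$ and
$s\le|df(z)|\le2s$ is at most~$C$. Summing a geometric series then gives
\begin{equation}\label{sparse_e}
\sum c_\phi|df(z)|^\theta\le C\max|df(z)|^\theta,\qquad\theta=\tfrac12,1.
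\end{equation}
Define $\bar w_\phi$ as $w_\phi$, but with the amplitudes, the positive factors
$\Gamma_k$, and the positive factors $\tr{\cdot}$ of an auxiliary frame replaced by~1.

\begin{lmm}\label{sparse_lmm}
The family $\bar w_\phi$ is sparse.
\end{lmm}

\begin{proof}
By continuity, we may assume that $\Si$ is smooth. Lift to the hyperbolic plane.
The site frames in question have length comparable to one number~$t$, and their
endpoints lie in a ball of radius~$Ct$. If $\Gamma_k(v)>0$, the initial point has
$t_x<3$ and sees at most $3k+6$ scales below $t$ among the points with $t_q\le3$.
By Lemma~\ref{few_lmm}, there are at most $CK_0^k$ such points, with $K_0$ absolute.
We take $K=2K_0$.
All auxiliary frames have comparable length. A set of diameter $c_1$ contains at most
$k$ points $y_i$ with $\delta_{i,k}>c_1$, and $\sum k\cdot k^{-3}<\infty$.
\end{proof}

Koebe's theorem bounds the higher derivatives of $f$ by $C|df|$. Therefore,
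\begin{equation}\label{nubd_e}
|\nu|\le C\ep\rho_Q,\qquad |\nabla^j\nu|\le C\ep e^{-T},\qquad
|\nabla^j\nu|\le C\ep\qquad(j\le5)
\end{equation}
in the three respective situations of Lemma~\ref{f_lmm}.

\subsection{Variation of the domain}

Let $B_m\to B$ be the space of stable curves with $m$ additional marked points~$Q$.
Let $\Theta$ be the Chern form of the hyperbolic metric on the logarithmic dualizing
sheaf of the family over~$B$. Over the smooth fibers, $\Theta$ is semipositive.
It restricts to $dA/2\pi$ on the fibers, and the fibers are $\Theta$-orthogonal to the
lifts of tangent vectors given by harmonic Beltrami differentials \cite{W2,W3}.
Put
$$\varpi=\om_{\rm WP}+\sum_ia_i\,y_i^*\Theta,$$
where $\om_{\rm WP}$ is the form of $(\Si,Q)$. Let $B_m^\circ\subset B_m$ be a
dense Zariski open set over which the curves are smooth and $\varpi$ is K\"ahler.
(None of our sections $y_i$ will coincide with a marked point identically.)

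A tangent vector of $\varpi$-length~1 is represented by a smooth Beltrami
differential $\mu$ with
\begin{equation}\label{mu_e}
\int|\mu|^2\rho_Q^2\le C,\qquad|\nabla^j\mu|_\rho\le C(1+h)^{1/2}\quad(j\le3).
\end{equation}
Indeed, the harmonic representative satisfies these bounds away from the punctures by
the mean value inequality. On each cusp disc, we remove it near the puncture by
subtracting $\dbar$ of a cut-off local solution vanishing there.
We keep the smooth surface and $Q$ fixed, deform the complex structure by~$\mu$,
and denote derivatives by a dot. The velocity $\dot y_i$ of $y_i$ relative to the
harmonic lift satisfies $a_i|\dot y_i|^2\le C$.

\begin{lmm}\label{var_lmm}
\begin{enumerate}
\item For a site frame, $|\dot f|_{C^{1/2}(D_{2A})}\le C$.
\item If $\inj(x)\ge c$, the variation of the uniformizing coordinate of $\Si^*$ is
bounded in $C^{1/2}$ on $\{|v|_h\le\frac12\}$, modulo an infinitesimal isometry.
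With the same normalization, the lifts of $y_i$ there move with speed at most
$C(1+|\dot y_i|)$.
\item If also $|\dot t_x|\le1$ for all $x$, then
$|\dot w_\phi|\le C\bar w_\phi$ and $|\dot\nu|_{C^1(\rho)}\le C\ep e^{-h/2}$.
The last bound also holds if some of the weights are held fixed.
\end{enumerate}
\end{lmm}

\begin{proof}
Lemma~\ref{f_lmm} and~\eqref{mu_e} give $|\mu|^2|df|^2\le C\rho_Q^2$.
Since frames have bounded multiplicity, it follows that
\begin{equation}\label{L4_e}
\int_{D_{3A}}|\mu|^4\,dA(\ze)\le C.
\end{equation}

(1) In the coordinate $\ze$, the universal cover is $D_R$ with $R=1/|v|_h$.
Extend $\mu$ to $\C$ by reflection. The deformed coordinate is the solution of the
Beltrami equation fixing $0,1,\infty$. By~\cite[Chapter~V]{Ah},
$$\dot f(\ze)=-\frac1\pi\int_\C\mu(z)\frac{\ze(\ze-1)}{z(z-1)(z-\ze)}\,dA(z).$$
The region $D_{3A}$ and its reflection are handled by~\eqref{L4_e}. The rest is
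bounded by a multiple of $\int_{3A<|z|<R}|\mu||z|^{-3}$.

By $|v|_0\le3$ and the collar lemma, an orbit of the deck group has at most $Cs$ points
in $D_s$ for $1\le s\le R/2$. It has at most $CRe^s$ points within hyperbolic distance
$s$ of~0. Thus the function
$$\Phi(z)=(1+|z|)^{-3/2}(1-|z|^2/R^2)^2$$
has bounded sum over each orbit, and $\int_{D_R}|\mu|^2\rho_Q^2\Phi\le C$.
Comparison with $\C-\{0,1\}$ and with $D_R$ gives
$\rho_Q^{-1}\le C|z|\log|z|\,(1-|z|^2/R^2)$ for $|z|\ge3A$. Hence
$\int|z|^{-6}\rho_Q^{-2}\Phi^{-1}\le C$ over this region.
The Cauchy-Schwarz inequality proves the claim.

(2) Let $\mu_0$ be the harmonic projection of $\mu$ on~$\Si^*$. Then
$\mu-\mu_0=\dbar V$ for a vector field $V$ vanishing at the marked points.
In the hyperbolic metric of~$\Si^*$, Bochner's formula gives
$\|V\|_{L^2}\le C\|\mu\|_{L^2}\le C$.
By~\eqref{L4_e} for small frames covering the region, $V$ is bounded there
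in~$C^{1/2}$. The variation of the hyperbolic metric along $\mu_0$ is, up to a constant,
the real part of the associated quadratic differential~\cite{W2}.
It is bounded on the region with all derivatives.

(3) The weights are built by minima and maxima from the $t_x$, ratios of arcs,
and lengths in the thick part of~$\Si^*$. Where these quantities affect the weights,
their derivatives are bounded by (1) and~(2). For the auxiliary frames, we also use
$a_i\max_{l\le i}|\dot y_l|\le C$. This bounds~$\dot w_\phi$.

Let $s=|df(z)|_\rho\le Ce^{-h}$. On a small $\rho$-disc around~$z$, the function
$\dot f$ of a site frame has oscillation $O(s^{1/2})$ and satisfies
$\dbar\dot f=\mu\,\partial f$. Schauder estimates give
$|d\dot f|_{C^2(\rho)}\le Cs^{1/2}$. For an auxiliary frame, there is an extra factor
$1+|\dot y_i|+|\dot y_l|$, which is absorbed by the amplitudes.
Now apply~\eqref{sparse_e}.
\end{proof}

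\section{Proof of Theorem~\ref{main_thm}}\label{pf_sec}

\subsection{A priori estimates}

For smooth $\Si$, let $\widetilde P\subset\widetilde Q$ be the preimages of
$P\subset Q$ in the universal cover of a component of~$\Si^*$.

\begin{prp}\label{apriori_prp}
There are $C$ and $a\in(0,\frac16)$, independent of $A$, $c_0$, and the $\la_i$,
such that for $\ep$ small every solution has the following properties.
\begin{enumerate}
\item The curve $(\Si,P)$ is stable, and $|Q|\le Cn$.
\item $|\nabla^jdu|_\rho\le Ce^{-3ah}$ for $j\le3$.
\item If $\Si$ is smooth, $x,y\in\widetilde Q$, and $0<d(x,y)\le1/C$, there is
$q\in\widetilde P$ with $d(x,q)\asymp d(x,y)$.
\end{enumerate}
The set $\cK\subset\cB$ of all solutions, for all values of the parameters, is compact.
\end{prp}

\begin{proof}
We choose $\ep$ so that the bounds $C\ep$ in~\eqref{nubd_e} are as small as needed.

We first show that $|du(0)|\le\delta$ for every embedded disc $D_1\subset\Si^*-P$.
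Otherwise, maximize $(1-|\ze|)|du|$ and rescale. This gives such a disc with
$|du(0)|=\delta/4$ and $|du|\le\delta/2$. By Lemma~\ref{site_lmm}(1), the sites in it
are $c$-separated. So $\nu$ is $C^5$-small on $D_{3/4}$ by~\eqref{nubd_e}.
By elliptic regularity, $u$ is close to an element of~$\cK_0$.
This contradicts Lemma~\ref{site_lmm}(2).

Now let $[-T,T]\times S^1\subset\Si^*-P$ be embedded. Away from its ends,
$|du|\le\delta$, the sites are $c$-separated, and $\nu$ is small.
By~\eqref{decay_e}, the circles at distance at least $T_0$ from the ends have images
of length less than~$r/2$, where $T_0$ is a constant.
Lemma~\ref{site_lmm}(1) therefore implies:
\begin{itemize}
\item[$(*)$] if such a circle passes through a site, it bounds a disc in $\Si^*$
containing no other site.
\end{itemize}

An unstable component of $(\Si,P)$ is swept out by loops with short images.
It thus has zero $\om$-area, contrary to~\eqref{pos_e}. Let $Q_\alpha=Q\cap\Si_\alpha$.
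The energy identity, \eqref{nubd_e}, and the Gauss-Bonnet formula give
\begin{equation}\label{en_e}
c|Q_\alpha|\le\frac12\int_{\Si_\alpha}|du|^2
\le\int_{\Si_\alpha}u^*\om+C\ep^2(\chi_\alpha+|Q_\alpha|).
\end{equation}
Summing over $\alpha$ proves~(1).

On the thick part and the necks, (2) follows from the gradient bound,
\eqref{decay_e}, \eqref{nubd_e}, and elliptic regularity. On a cusp disc,
\eqref{decay_e} bounds $du$ in $L^q$ for some $q>2$, which suffices for bootstrapping.

For (3), let $t=d(x,y)$ and let $C_1$ be large. If $t\le\inj(x)/C_1$, apply $(*)$
to an annulus around $x$ through~$y$. Otherwise, $x$ lies deep in the thin part
of~$\Si^*$. Applying $(*)$ to an essential annulus through $x$ gives a strong site
within $C\inj(x)$ of~$x$. Its lifts are spaced by at most $C\inj(x)$, so one of them
is at distance comparable to~$t$.

For a sequence of solutions, we may assume that $b$, $(\Si,Q)$, and the parameters
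converge. By~(2), the maps subconverge, with no loss of area in the necks.
By Lemma~\ref{site_lmm}(1), each $I_x$ has bounded $\rho$-diameter.
So \eqref{en_e} holds for the limit. If $\chi_\alpha\le0$, then $Q_\alpha\ne\emptyset$,
and the area of $\Si_\alpha$ is a positive integer. If $\chi_\alpha>0$, this area is at
least $-C\ep^2\chi_\alpha$. Thus the limit lies in~$\cB$.
It is a solution by the continuity of~$\nu$.
\end{proof}

\subsection{Comparison with the virtual class}\label{vfc_subs}

By Thom's theorem, we may assume that the insertions are dual to closed oriented
submanifolds. Let $Z_s$ be their preimages in a tubular neighborhood of $X$ in
Euclidean space. At each marked point $z_s$, impose the condition
\begin{equation}\label{con_e}
u(z_s)+\theta_s\in Z_s,
\end{equation}
where $\theta_s$ is a further independent parameter, uniform in a small cube.
The relevant part of $Z_s$ is a finite union of graphs with bounded derivative over
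coordinate subspaces. On each of them, \eqref{con_e} expresses some coordinates
$\theta_s'$ of $\theta_s$ in terms of $u(z_s)$ and the other coordinates.

We assume that $\deg\Omega=2\dim B$. On a small open subset of~$\cB$, the sites and
frames can be labeled. The expected number of solutions of \eqref{nu_e} and
\eqref{con_e} in a Borel set is then defined, and it does not depend on the labeling.
Let $\mathcal E$ be the total mass of the resulting measure on~$\cB$.

\begin{prp}\label{vfc_prp}
Almost surely, the solutions satisfying~\eqref{con_e} are isolated, have local degree
$\pm1$, and lie over the sets~$B_m^\circ$. Moreover, $|\int_B\Omega|\le\mathcal E$.
\end{prp}

\begin{proof}
{\it Step 1: a local model.}
Stratify $B_m$ by smooth varieties over which the topological type is constant,
with open stratum~$B_m^\circ$. A solution with $|Q|=m$ and an ordering of $Q$ determine
a point $\mathsf c$ of a stratum and a vector $t\in\R^m$, and $u(Q)\subset Y$.
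We treat $\mathsf c$ and $t$ as independent variables. Then $\nu$ is an ordinary
inhomogeneous term. Let $D$ be the linearization of $\dbar_J-\nu$ on vector fields $\xi$
tangent to $Y$ along~$Q$. Suppose $\cF$ is a finite set of frames of positive weight
and $I$ is an integer such that
\begin{equation}\label{op_e}
(\xi,\gamma)\mapsto D\xi-\Lambda\gamma,\qquad
\Lambda\gamma=\sum_{\phi\in\cF,\,i\le I}\gamma_{\phi,i}\,\phi_*(\la_i\,d\bar\ze),
\end{equation}
is onto. Replace the corresponding coefficients $\ep w_\phi e_{\phi,i}$
in~\eqref{nu_e} by free variables~$\gamma_{\phi,i}$. Fix the other $e_{\phi,i}$ and the
coordinates of $\theta_s$ not in~$\theta_s'$.

The equation is smooth in $\mathsf c$ and the weights, and the weights are Lipschitz
in~$(\mathsf c,t)$. So the nearby solutions $(\mathsf c,t,u,\gamma)$ form a Lipschitz
manifold~$\cS$, fibered over $(\mathsf c,t)$ with smooth fibers.
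The solutions of the original problem are the preimages of the remaining parameters
under the locally Lipschitz map
\begin{equation}\label{Psi_e}
\Psi=\Big(\frac{\gamma_{\phi,i}}{\ep w_\phi},~t_x-\si_x,~\theta_s'\Big)
\end{equation}
on~$\cS$. By the index formula, the dimension of its target exceeds $\dim\cS$ by the
real codimension of the stratum.

Suitable $\cF$ and $I$ always exist. A component surviving stabilization carries an
auxiliary frame of positive weight. Since $(\Si,P)$ is stable, every other component
carries an arc between strong sites that defines a frame of positive weight.
By unique continuation, no nonzero element of the cokernel of $D$ is orthogonal to all
the forms $\phi_*(\la_id\bar\ze)$.

A Lipschitz image of a space of smaller dimension has measure zero.
In equal dimensions, the same holds for the image of the set where the map has no
invertible derivative. Countably many local models suffice, so Fubini's theorem gives
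the first claim.

\smallskip\noindent{\it Step 2: a multisection.}
Choose $M'$ larger than the number of sites and frames that matter near any point
of~$\cK$. Draw $M'$ independent copies of the parameters $(\tau,(e_i)_i)$.
Locally on~$\cB$, assign distinct copies to the sites and frames in all possible ways,
with equal weights. The restriction of a uniformly random injection is uniformly random.
These local families of branches therefore define one continuous multisection $\nu$
near~$\cK$. The expected weighted number of its zeros satisfying~\eqref{con_e}
is~$\mathcal E$. We fix a draw for which Step~1 applies to all branches.

\smallskip\noindent{\it Step 3: its zeros compute the invariant.}
We recall the construction of \cite[Section~4]{AMS}; see also~\cite{HS}.
There are a compact Lie group $G$ and a versal $G$-equivariant family $\cC\to F$ of
projectively embedded curves over a smooth base. On the space of pairs
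$(\varphi\in F,\,u:\cC_\varphi\to X)$, there is a section $s_0$ of a bundle of finite
rank which imposes a slice condition. Its zero set modulo $G$ is an open subset of the
space of maps. This part of the construction uses the positivity~\eqref{pos_e},
but not the Cauchy-Riemann equation. We can thus arrange for the open subset to contain
the compact set~$\cK$.

Let $W$ be a finite-dimensional $G$-space of inhomogeneous terms on $\cC\times X$,
supported away from the nodes. The regular solutions $(\varphi,u,w)$ of
$\dbar_Ju=w(\cdot,u)$ form an oriented topological manifold, submersive over~$F$.
For $W$ large, the virtual class is the localized Euler class of $(s_0,w)$,
and it does not depend on the choices. The stabilization map $F\to\M$ is flat, so
$\int_B\Omega$ is computed on the fiber product of this chart with~$B$.

By Lemma~\ref{site_lmm}(3), the preimage of $\cK$ has a closed invariant neighborhood
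$\mathcal N$ on which the points of $Q$ stay apart from each other and from the nodes
and marked points. Over~$\mathcal N$, the branches of $\nu$ lie in a compact family
of forms on the fibers of $\cC\times X$. They decay exponentially in the necks
by~\eqref{nubd_e}. Cut them off deep in the necks and approximate them by elements
of~$W$, using a partition of unity on this family and averaging over~$G$.
This gives continuous equivariant $W$-valued multisections~$\nu_W$.
As $W$ grows, they converge to $\nu$ smoothly away from the nodes, with uniform decay.

Consider the zeros in $\mathcal N$ of $(s_0,w-\varsigma\nu_W)$ for $\varsigma\in[0,1]$.
By \eqref{cyl_e} and elliptic estimates, they form compact sets. As $W$ grows,
these sets accumulate only on the preimage of~$\cK$, since $\varsigma\nu$ is again of
the form~\eqref{nu_e}. For $W$ large, they thus avoid $\partial\mathcal N$ and lie in
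the regular locus. Averaging the pullbacks of a Thom cocycle over the branches
(cf.~\cite{FO,CMS}), we conclude that $(s_0,w-\nu_W)$ and~\eqref{con_e}
compute~$\int_B\Omega$.

The zeros of this system accumulate at the finitely many solutions of Step~1,
which have smooth domains. Near each of them, the system is a finite-dimensional
reduction of a small compact perturbation of the original Fredholm problem.
Its local degree is therefore~$\pm1$. So $|\int_B\Omega|$ is at most the weighted number
of solutions. We now average over the draw.
\end{proof}

\subsection{A uniform right inverse}

Consider a solution with smooth domain. Let $\Si_L$ be the set $\{h\le L\}$ with the
$\rho$-discs of radius $e^{-L}$ around the marked points removed.
In the fiber over~$b$, choose measurably a maximal family of cells $\Delta$ with
$4c_1$-separated centers. There are at most $C\chi$ of them.
Let $a(\Delta)$ be the amplitude of the first point $y_i$ in~$\Delta$, and put
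$$\mathcal W(b)=\exp\Big(\sum_ia_i\Big)\prod_\Delta a(\Delta)^{-1}.$$

\begin{lmm}\label{F_lmm}
Given $L$, take $A$ large and then $c_0$ small. There is a set $\cF$ of at most $Cn$
frames, depending only on $b$ and~$P$, with the following properties.
\begin{enumerate}
\item Its indicator function is sparse.
\item Every $z\in\Si_L$ has a local inverse $f$ of a frame in $\cF$ with
$|f(z)|\le A/2$ and $|df(z)|\ge c\rho$.
\item $\prod_{\phi\in\cF}w_\phi^{-1}\le C^n\mathcal W(b)^C$.
\end{enumerate}
\end{lmm}

\begin{proof}
Let $N_l$ and $x^*(x,l)$ be given by Lemma~\ref{net_lmm} for $P\subset\Si^*$.
For $x,x'\in N_l$, take
\begin{itemize}
\item the shortest arc from $x^*(x,l)$ to $x^*(x',l)$ if
$10^{1-l}\le d(x,x')\le10^{3-l}\le\frac12\inj(x)$;
\item a shortest loop at $x^*(x,l)$ if $10^{1-l}\le\inj(x)\le10^{3-l}$.
\end{itemize}
Keep those with $|v|_h\le1/(16A)$. Add the auxiliary frames joining the first points of
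two chosen cells whenever their distance lies in $[2c_1,20c_1]$.
The sets $N_l$ and the cells are separated. This gives~(1) and, with
Lemma~\ref{net_lmm}, the bound on~$|\cF|$.

(2) Let $s$ be the ratio at $z$ of the hyperbolic metric of $\Si^*$ to~$\rho$.
Then $s\le C_L\inj(z)$, because a $\rho$-disc of definite radius around $z$ embeds
in~$\Si^*$. Suppose $s$ is small. We claim that $\widetilde Q$ has two points within
$C_Ls$ of a lift of $z$ at distance at least $s/C_L$ from each other.
If not, rescale a sequence of counterexamples by~$1/s$. The complements of
$\widetilde Q$ converge to $\C$ minus at most one point, so $\rho_Q\to0$ there.
This contradicts $\rho\le C_L\rho_Q$ near~$z$.

Two applications of Proposition~\ref{apriori_prp}(3) give such a pair
in~$\widetilde P$. If its distance is at most $\inj(z)/1000$, an arc of the first type
above has length comparable to $s$ and starts within $C_Ls$ of~$z$.
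Otherwise, a loop of the second type does. This proves~(2) for $A\ge C_L$, provided
$s\le c/A$. If $s\ge c/A$, then $\inj(z)\ge c_0$ for $c_0$ small.
One of the auxiliary frames then has the required property.

(3) The chosen arcs have $|v|_0\le2$ and endpoints with $t_x\le2$.
So $\Gamma_k(v)=1$ once $k$ exceeds a fixed multiple of the number of scales below $|v|$
at which its initial point sees~$\widetilde Q$. By Proposition~\ref{apriori_prp}(3),
this number is at most $C(1+k_P(x^*,10^{-l}))$. By Lemma~\ref{net_lmm}, the site frames
thus contribute at most~$C^n$.

Suppose $n_i$ earlier points lie within $2c_1$ of the first point $y_i$ of a cell,
with total amplitude~$s_i$. Then $w_i\ge a_i(1+n_i)^{-3}$ and $1+n_i\le e^{s_i}/a_i$.
Each $y_l$ contributes to boundedly many of these~$s_i$, and each cell is used by
boundedly many frames.
\end{proof}

Let $|\cdot|_{j,z}$ be the $C^j$-norm on the unit $\rho$-disc around~$z$.
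For one-forms $\eta$ and vector fields $\xi$ along~$u$, put
$$\|\eta\|=\sup_ze^{ah(z)}|\eta|_{1/2,z},\qquad\|\xi\|=\sup|\xi|+\|d\xi\|,\qquad
\|\gamma\|=\max|\gamma_{\phi,i}|.$$

\begin{lmm}\label{inv_lmm}
There are $L$ and $I$ such that, for $\cF$ as in Lemma~\ref{F_lmm} and $\ep$ small,
the operator~\eqref{op_e} is bounded by $C$ and has a right inverse bounded by~$C$.
\end{lmm}

\begin{proof}
Boundedness follows from Proposition~\ref{apriori_prp}(2) and~\eqref{sparse_e}.
Since $D$ differs by $O(\ep)$ from the linearization $D_0$ of~$\dbar_J$,
it suffices to treat~$D_0$.

Shorten the necks and shrink the discs covering $\Si$ by a bounded amount, so that each
piece maps into a chart of~$X$ and contains at most one marked point or point of~$Q$.
On each piece, $D_0=\dbar+E_j$, with $E_j$ of order zero and
$|E_j|_{2,z}\le Ce^{-3ah}$. The operator $\dbar$ has a uniformly bounded right inverse
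$R_j$ on each piece, whose values vanish at the special point if there is one.
On a neck, the constant Fourier mode is integrated, using $\int e^{-ah}\le C$.
The other modes are inverted by a kernel decaying like~$e^{-|s-s'|}$.

Let $\{\vartheta_j\}$ be a subordinate partition of unity and
$R\eta=\sum\vartheta_jR_j\eta$. The error
$$\eta'=D_0R\eta-\eta=\sum_j(\dbar\vartheta_j+\vartheta_jE_j)R_j\eta$$
vanishes at the marked points and satisfies $|\eta'|_{3/2,z}\le Ce^{-3ah}\|\eta\|$.
Cutting it off outside $\Si_L$ thus changes it by at most $Ce^{-aL}\|\eta\|$.
These constants do not depend on~$A$. Fix $L$ so that the change is at most
$\frac14\|\eta\|$, and then fix $A$ and~$c_0$.

Use Lemma~\ref{F_lmm}(2) and a finer partition of unity to write the cut-off error as
$\sum_{\phi\in\cF}\phi_*(\la_\phi d\bar\ze)$ along~$u$. The sections $\la_\phi$ of $TX$
are obtained by orthogonal projection from Euclidean space. They are supported in
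$D_{2A/3}\times X$ and bounded by $C\|\eta\|$ in~$C^{3/2}$.
Such sections form a precompact set in~$C^1$. For any $\ep_2>0$, there is thus $I$ such
that each $\la_\phi$ is within $\ep_2\|\eta\|$ in $C^1$ of a combination of
$\la_1,\ldots,\la_I$ with coefficients $O(\|\eta\|)$.
By~\eqref{sparse_e}, the total approximation error is at most $C\ep_2\|\eta\|$.

For $\ep_2$ small, we obtain $(\xi,\gamma)$ of norm at most $C\|\eta\|$ with
$\|D_0\xi-\Lambda\gamma-\eta\|\le\frac12\|\eta\|$. All choices can be made linearly
in~$\eta$, by first applying a finite-rank smoothing operator to~$\la_\phi$.
A Neumann series gives the right inverse.
\end{proof}

\subsection{The expected number of solutions}

\begin{prp}\label{count_prp}
There is $C_2$, independent of the sections $y_i$ and their amplitudes, such that
$$\mathcal E\le C_2^n\sum_{m\le C_2n}\frac1{m!}\int_{B_m^\circ}\mathcal W^{C_2}e^{\varpi}.$$
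\end{prp}

\begin{proof}
Each solution has $m!$ orderings of~$Q$. There are at most $C^n$ choices of the subset
$P$ and of the graphs in~\eqref{con_e}; we fix them.
Partition $B_m^\circ$ into Borel sets on which $\cF$ is constant.
Use the local model of Proposition~\ref{vfc_prp} with $\cF$ and $I$ as in
Lemma~\ref{inv_lmm}. Let $\cS'\subset\cS$ consist of the points that are solutions of
the original problem, with these $Q$ and~$P$, for some admissible value of~$\Psi$.
The target of $\Psi$ has dimension at most~$Cn$, and the density of the parameters is
at most~$C^n$. By the area formula, it suffices to bound
$\int_{\cS'}|\mathrm{Jac}\,\Psi|$ uniformly in the fixed parameters.

On the fibers of~$\cS$, use the density that gives measure~1 to the unit ball of
$\|\xi\|+\|\gamma\|$ in each tangent space. On the base, use $e^\varpi$ and Lebesgue
measure in $t\in[1,5]^m$.

\smallskip\noindent{\it The fibers of $\cS'$ have measure at most $C^n$.}
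Fix a small $r_1$. By Proposition~\ref{apriori_prp}(2), the restrictions of the maps $u$
to one disc or neck are covered by at most $C$ balls of radius $r_1$ in the norm above.
This is uniform in the length of the neck, since the decay rate $3a$ exceeds the
weight~$a$. There are at most $Cn$ pieces, and $\|\gamma\|\le C\ep$.
So a fiber of $\cS'$ is covered by $C^n$ sets of diameter $O(r_1+\ep)$.

On one such set, write $u=\exp_{u_0}\xi$ for a metric on $X$ in which $Y$ is totally
geodesic. The derivative of the equation differs by $O(r_1+\ep)$ from the
operator~\eqref{op_e} at~$u_0$. Indeed, each nonlinear term contains a factor $du_0$,
$d\xi$, or a sparse sum of frames, and these carry the weight.
By Lemma~\ref{inv_lmm}, the projection to the kernel along the right inverse is then
2-bi-Lipschitz on the set. Its image lies in a ball of bounded radius in a normed space
of dimension at most~$Cn$. The claim follows.

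\smallskip\noindent{\it The Jacobian.}
The derivative of the equation along a unit vector in the variables $(\mathsf c,t)$
has bounded norm, by \eqref{mu_e}, Proposition~\ref{apriori_prp}(2), and
Lemma~\ref{var_lmm}(3). Applying the right inverse, we obtain a linear horizontal lift
to $\cS$ with $\|\xi\|+\|\dot\gamma\|\le C$.

We check that $\si_x$ has bounded derivative along such lifts and along unit vertical
vectors. By Lemma~\ref{site_lmm}(1) and Proposition~\ref{apriori_prp}(2), the metric
$\rho$ is comparable to $|\ell|$ on $\{|\ell v|\le r\}$. The size of this ellipse is thus
comparable to the smaller of the length of the shortest arc from $x$ and the radius of
the domain of~$\exp_x$. If that arc is a frame, apply Lemma~\ref{var_lmm}(1) to it.
Otherwise, apply Lemma~\ref{var_lmm}(2). At the scale of the ellipse, the variation of
the coordinate is then bounded on $\{|\ell v|\le3r\}$. By Schauder estimates, it is
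$C^2$-bounded on $\{|\ell v|\le r\}$. The quantity $|v|_0$ affects $\si_x$ only when
the ellipse has size comparable to $\min(1,\inj(x))$, and the same two statements then
bound its variation. The dependence on $u$ involves only $\sup|\xi|$ and $d\xi$ on the
smaller ellipse. This proves the assertion.

Multiply each of the first components of~\eqref{Psi_e} by the value of $\ep w_\phi$ at
the given point. Every row of the resulting derivative has norm at most~$C$, both on
the vertical normed space and on the horizontal Euclidean space.
Expand the determinant by Laplace's rule into at most $2^{Cn}$ products of a vertical
and a horizontal minor. A vertical minor is at most~$C^n$, since the unit ball is mapped
into a cube of bounded side. A horizontal minor is at most $C^n$ by Hadamard's
inequality. By Lemma~\ref{F_lmm}(3),
$$|\mathrm{Jac}\,\Psi|\le C^n\prod_{\phi\in\cF}(\ep w_\phi)^{-I}
\le C_2^n\,\mathcal W^{C_2}.\qedhere$$
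\end{proof}

\subsection{Choice of the auxiliary points}\label{aux_subs}

We now prove Proposition~\ref{main_prp}. We may assume that $B$ is connected.
Both sides of the inequality are multiplied by the degree if $B$ is replaced by a
generically finite cover.

Let $\psi$ be the class of the logarithmic dualizing sheaf on the universal curve.
We use the following facts. The hyperbolic metric on this sheaf has plurisubharmonic
weights, which are continuous except that they tend to $-\infty$ at the nodes and
marked points. The form $\om_{\rm WP}$ extends to a positive current with continuous
potentials representing~$\ka$; see \cite{W1,W2,W3}.
If a positive current in a nef class is smooth on a Zariski open set, its volume there
is at most the intersection number~\cite{Bo}. Thus
\begin{equation}\label{vol_e}
\int_{B_m^\circ}e^\varpi\le\int_{B_m}e^{[\varpi]}.
\end{equation}

\noindent{\it Random divisors.}
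On the universal curve of the $j$-th factor of~$\M$, let $\chi_j=2g_j-2+N_j$ and
$\ka_j$ be the corresponding $\ka$-class. The class $\psi+\ka_j/\chi_j$ is ample.
Give it the product of the hyperbolic metric and a Fubini-Study metric from the base.
Take the maximum of its weight and a Fubini-Study weight minus a large constant.
The result is continuous and plurisubharmonic, and is unchanged on the cells.
A continuous plurisubharmonic metric on an ample bundle is a uniform limit of
Fubini-Study metrics \cite[Section~7]{BE}. Uniform convergence of weights implies
convergence of the curvature against bump functions on the cells, uniformly in the cell.

There is therefore a linear system in a multiple of $\psi+\ka_j/\chi_j$ with the
following property. If $\mathsf D$ is a random hyperplane section, a uniformly chosen
point of its intersection with a given smooth fiber lies in any given cell with
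probability at least~$c/\chi_j$.

\smallskip\noindent{\it A reserve of points.}
By compactness, finitely many hyperplane sections meet every cell of every fiber in an
isolated point. After a generically finite base change, they split into sections.
Give all of these sections one amplitude~$a_*$. We take it so small that their total
amplitude is at most~1 and
\begin{equation}\label{res_e}
\int_Be^{\ka+a_*\sum y^*\psi}\le2\int_Be^\ka.
\end{equation}

\smallskip\noindent{\it The main points.}
Let $\ep'$ be a small constant. For each~$j$, choose independent random divisors
$\mathsf D_{j,1},\mathsf D_{j,2},\ldots$. Give $\mathsf D_{j,i}$ the amplitude
$e^{-\ep'i/\chi_j}$, and stop once this falls below~$a_*$.
The total amplitude is at most~$C\chi$.
Let $B'\to B$ be a resolution of the union of the dominant components of the fiber
product of these divisors, and $\deg$ be its degree. Each divisor gives a section
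over~$B'$. We order all sections by amplitude and apply
Propositions~\ref{vfc_prp} and~\ref{count_prp} to~$B'$.

Apply the second inequality of Lemma~\ref{KT_lmm} once for each divisor.
Then apply the first one $m$ times, using that adding a marked point changes $\ka$ to
$\pi^*\ka+\psi$. With \eqref{vol_e} and~\eqref{res_e}, this gives
\begin{equation}\label{volm_e}
\frac1{\deg}\int_{B_m'^\circ}e^\varpi
\le C^\chi\,3^m\frac{(\chi+m)!}{\chi!}\int_Be^\ka\le C^{\chi+m}\,m!\int_Be^\ka.
\end{equation}

It remains to insert the factor $\mathcal W^{C_2}$. Write
$\varpi=\varpi_0+\sum a_iy_i^*\Theta$, where the sum is over the main points. Then
$$e^\varpi=\sum_Te^{\varpi_0}\prod_{i\in T}\big(e^{a_iy_i^*\Theta}-1\big),$$
summed over the sets $T$ of main points. The top-degree parts of all terms are
nonnegative. They vanish unless $|T|\le\dim B\le\frac32\chi$.
The term indexed by $T$ does not involve the points outside~$T$.

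Fix $T$, the divisors in~$T$, and $b\in B$. Averaged over the other divisors and over
the sheets of~$B'$, the points outside $T$ are independent, with the distribution above.
On the $j$-th component, renumber them and extend them to an infinite independent
sequence. Let $i(\Delta)$ be the index of the first one in~$\Delta$.
If $T_j$ is the part of $T$ on this component, then
$$a(\Delta)\ge\exp\big(-\ep'(i(\Delta)+|T_j|)/\chi_j\big).$$
This holds even if that point is not among our sections, because of the reserve.

Let $\mathsf t_k$ be the waiting time for a new cell when $k$ cells of the component are
still empty. Then $\sum_\Delta i(\Delta)=\sum_kk\,\mathsf t_k$.
Conditionally on the past, $\mathsf t_k$ is dominated by a geometric variable with
success probability $ck/\chi_j$. If $C_2\ep'\le c/4$, the conditional expectation of
$\exp(C_2\ep'k\,\mathsf t_k/\chi_j)$ is thus at most~3.
There are at most $C\chi_j$ cells. So $\mathcal W^{C_2}$ is bounded by a function of
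the points outside $T$ whose expectation is at most $C^{\chi+|T|}\le C_3^\chi$.

Summing over $T$ and using~\eqref{volm_e}, we obtain
$$\Big|\int_B\Omega\Big|
\le C_2^n\sum_{m\le C_2n}\frac1{m!}\,
\mathbb E\bigg[\frac1{\deg}\int_{B_m'^\circ}\mathcal W^{C_2}e^\varpi\bigg]
\le C^n\int_Be^\ka.$$
This proves Proposition~\ref{main_prp} and Theorem~\ref{main_thm}.\qed

\section{Key counting estimates}\label{comb_sec}

The \textsf{scale} of a distance $t>0$ is $\lfloor\log_{10}t\rfloor$.
For a discrete subset $P$ of a metric space, let $k_P(x,t)$ be the number of scales
among the distances $0<d(x,q)\le t$ with $q\in P$.

\begin{lmm}\label{few_lmm}
There is an absolute constant $K_1$ such that a subset of the hyperbolic plane of
diameter at most $t\le1$ contains at most $K_1^k$ points $x\in P$ with $k_P(x,t)\le k$.
\end{lmm}

\begin{proof}
This is clear for $k=0$. Suppose the set of these points has diameter $t'>0$.
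Each of them sees another at distance at least~$t'/2$, and so has $k_P(x,t'/21)\le k-1$.
Divide the set into $K_1$ parts of diameter at most $t'/21$ and use induction.
\end{proof}

The next lemma uses the trees of nets familiar from metric geometry; see~\cite{HM}.

\begin{lmm}\label{net_lmm}
Let $P$ be a finite subset of a hyperbolic surface and $N_0\subset N_1\subset\ldots$
be maximal $10^{-l}$-separated subsets of~$P$. There are points $x^*(x,l)\in P$ within
$2\cdot10^{-l}$ of $x\in N_l$ such that
$$\sum\big(1+k_P(x^*(x,l),10^{-l})\big)\le C|P|.$$
The sum is over the pairs $(x,l)$ for which $\inj(x)$ or some distance $d(x,q)$ with
$q\in P$ lies in $[10^{-1-l},10^{3-l}]$.
\end{lmm}

\begin{proof}
Call the pairs in the sum \textsf{active}. Make all pairs $(x,l)$ into a forest by
taking the parent of $(x,l+1)$ to be $(x',l)$, with $x'$ a nearest point of~$N_l$.
Each $q\in P$ determines a ray $(q_l,l)$, with $d(q,q_l)\le\frac{10}910^{-l}$.
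Cut the forest below each branching node into \textsf{segments}.
There are at most $2|P|$ segments, and $x$ is constant along each.

We claim that a segment has boundedly many active nodes. This is clear for the
condition on $\inj(x)$. Suppose $10^{-1-l}\le d(x,q)\le10^{3-l}$.
If $l<6$ or $x\notin N_{l-6}$, the segment starts within 6 levels of~$l$.
Otherwise, $q_{l+2}\ne x$, and $d(q_i,x)\le2d(q_{i+1},x)$ for $i\ge l-6$ by the choice
of parents. Hence
$$d(q_{l-6},x)\le2^9\,10^{3-l}<10^{6-l},$$
and so $q_{l-6}=x$. Some node $(x,i)$ with $l-6\le i\le l+1$ therefore branches.
Thus $(x,l)$ is near an end of its segment, which proves the claim.

Order the children of each branching node. From each segment, descend to its second
child and thereafter always to the first child. Let $x^*$ be the point of $P$ reached,
and use it for all nodes of the starting segment.
A segment lies on its own path and on at most one other. So all these paths together
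contain at most $C|P|$ active nodes, counted with multiplicity.

Finally, suppose $10^{-i}\le d(x^*,q)<10^{1-i}$ with $i\ge l$. One of $x^*$ and $q$ is at
distance between $\frac1210^{-i}$ and $12\cdot10^{-i}$ from the level~$i$ node of the path.
That node is active. So $k_P(x^*,10^{-l})$ is at most the number of active nodes on the
path.
\end{proof}

\begin{lmm}\label{KT_lmm}
Let $\pi:\cC\to B$ be a family of stable $N$-marked genus~$g$ curves with smooth generic
fiber over an irreducible projective variety, and $\chi=2g-2+N$.
If $E-\ka$ is nef and $\int_Be^E>0$, then for all $a\ge0$
$$\int_\cC e^{E+\psi}\le3\chi\int_Be^E,\qquad
\frac1\chi\int_\cC\Big(\psi+\frac\ka\chi\Big)e^{E+a\psi}\le e^{3a}\int_Be^E.$$
\end{lmm}

\begin{proof}
We have $\ka e^E=\sum_jj\,\ka^je^{E-\ka}/j!$, and $\ka^j=0$ for $j>\frac32\chi$.
Multiplying $e^E$ by $\ka$ thus increases its integral against a product of nef classes
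by a factor of at most~$\frac32\chi$.

Let $k=\dim B$ and $s_i=\int_\cC\psi^{i+1}E^{k-i}$. Then $s_0=\chi E^k$ and
$s_1=\ka E^{k-1}$, so $ks_1\le\frac32s_0$. By the Khovanskii-Teissier inequalities
\cite[Section~1.6]{La}, the sequence $s_i$ is log-concave. Hence
$$\int_\cC\psi^{i+1}e^E=\frac{s_i}{(k-i)!}\le\frac{s_0}{k!}\Big(\frac{ks_1}{s_0}\Big)^i
\le\chi\Big(\frac32\Big)^i\int_Be^E.$$
Summing over $i$ gives the first inequality. It also bounds the left side of the second
by $(2e^{3a/2}-1)\int_Be^E$, and $2e^{3a/2}-1\le e^{3a}$.
\end{proof}

\end{document}
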